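\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Regularization of the Loewner equation by noise]{Regularization of the Loewner differential equation by Brownian noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A continuous driving function of the chordal Loewner differential equation need not generate a curve. We prove that if $B$ is a Brownian motion and $\kappa>8$, then for every continuous function $\varphi$ the driving function $\varphi+\sqrt{\kappa}B$ almost surely generates a curve. The conformal maps satisfy a H\"older estimate which is uniform in $\varphi$, for every exponent below the optimal one for $\varphi=0$. The threshold is sharp: for each $\kappa<8$ there is a continuous $\varphi$ for which almost surely no curve exists. We deduce that fractional Brownian motion of any Hurst index less than $1/2$ generates a space-filling curve, and that so does almost every continuous function in the sense of prevalence. Multiple slits and the radial equation are also treated. The proof replaces the martingales of stochastic Loewner evolution by a translation invariant energy, which decreases because of Hardy's inequality.
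\end{abstract}

\maketitle

\section*{Introduction}
Suppose that $\xi:[0,T]\to\RR$ is continuous, and let $\HH$ denote the upper half-plane. For $\zeta\in\HH$, the \emph{chordal Loewner differential equation}
\begin{equation}\label{loewner}
\dot g_t(\zeta)=\frac{2}{g_t(\zeta)-\xi(t)},\qquad g_0(\zeta)=\zeta,
\end{equation}
can be solved up to a \emph{lifetime} $\tau(\zeta)$, which we take to be $\infty$ if the solution exists on all of $[0,T]$. The function $g_t$ maps $H_t=\{\zeta\in\HH:\tau(\zeta)>t\}$ conformally onto $\HH$, and we write $f_t=g_t^{-1}$. The \emph{driving function} $\xi$ is said to \emph{generate a curve} if there is a continuous $\gamma:[0,T]\to\overline{\HH}$, with $\gamma(0)\in\RR$, such that $H_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$ for every $t$. See Chapter 4 of \cite{Law} for this construction.

Every slit has a continuous driving function, and sometimes it can be calculated. For example, Tsai \cite{Tsai} found a differential equation for it when the slit is a lattice path or a trajectory arc of a suitable quadratic differential. In the opposite direction, the basic problem is to decide which functions generate a curve at all. Marshall and Rohde \cite{MR} proved that a function of small H\"older-$1/2$ seminorm generates a slit, and Lind \cite{Lind} showed that the sharp bound is $4$. The paper \cite{MR} also contains a H\"older-$1/2$ function which generates no curve. The driving function $\sqrt\kappa B$ of stochastic Loewner evolution (SLE$_\kappa$) generates a curve by the theorems of Rohde and Schramm \cite{RS} for $\kappa\ne8$ and of Lawler, Schramm and Werner \cite{LSW} for $\kappa=8$. This has been extended to classes of semimartingales whose drift has finite energy \cite{FS,MSY} and to classes of L\'evy processes \cite{PS}.

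These results use either the regularity of the driving function or a semimartingale structure. They say nothing about continuous functions which are much rougher than Brownian motion, although Shekhar \cite{Shek} has suggested that irregularity should itself help a curve to exist. In this paper we show that a Brownian component with $\kappa>8$ is enough, whatever function it is added to, and that $8$ cannot be replaced by a smaller number. This gives the existence of the curve for fractional Brownian motion of Hurst index less than $1/2$, for which we know of no earlier proof. It also shows that the continuous functions which fail to generate a curve form a negligible set.

The proof rests on an energy inequality for the moments of $f_t'$. The idea of deriving a closed parabolic equation for such moments and then applying energy estimates comes from the work of Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} on stochastic transport equations. Kinzebulatov, Sem\"enov and Song \cite{KSS} used it for drifts of Hardy type. Here the noise acts in only one of the two directions, and the point is to find a weighted energy which loses nothing when compared with the exact SLE martingales of \cite{RS,JVL}. To pass from moments to all times at once, we combine the forward flow with Koebe's theorem, following \cite{MSY,Yuan}.

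\section{Main results}
We always write $z=x+iy$. The symbol $\|\cdot\|$ denotes the supremum norm on $[0,T]$, and $B$ is a standard real Brownian motion.

\subsection*{Definition:} For $0<\alpha<1$ and $R>0$, let
\[
\Lambda_{\alpha,R}(\xi)=\sup\{y^{1-\alpha}|f_t'(x+iy)|:0\le t\le T,\ |x|\le R,\ 0<y\le1\}.
\]
We call $\xi$ \emph{$\alpha$-regular} if $\Lambda_{\alpha,R}(\xi)<\infty$ for every $R$.

\medskip
This says that the maps $f_t$ are locally $\alpha$-H\"older up to the boundary, uniformly in $t$. For $\kappa>8$ we put
\[
\alpha_\kappa=\left(\frac{\sqrt{\kappa+8}-4}{\sqrt{\kappa+8}-2}\right)^2 .
\]
This number increases from $0$ to $1$ as $\kappa$ increases from $8$ to $\infty$.

\begin{theorem}\label{main}
Suppose that $\kappa>8$ and $0<\alpha<\alpha_\kappa$. Then for every continuous $\varphi:[0,T]\to\RR$, the function $\xi=\varphi+\sqrt\kappa B$ satisfies
\begin{equation}\label{mainbound}
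\EE\,\Lambda_{\alpha,R}(\xi)\le C(\kappa,\alpha,T,R),
\end{equation}
where the constant does not depend on $\varphi$. Almost surely, $f_t(z)$ extends continuously to $[0,T]\times\overline\HH$, the function $\xi$ generates the curve $\gamma(t)=f_t(\xi(t))$, and
\[
H_t=\HH\setminus\gamma[0,t]\quad\text{for all }t\in[0,T].
\]
If $\alpha>\alpha_\kappa$, then $\sqrt\kappa B$ is almost surely not $\alpha$-regular.
\end{theorem}

For $\varphi=0$, the uniform H\"older estimate is due to Yuan \cite{Yuan}, and its optimality follows from the work of Johansson Viklund and Lawler \cite{JVL}. The content of the theorem is that no function $\varphi$, however rough, makes the exponent worse. By Fubini's theorem, $\varphi$ may also be any continuous process independent of $B$.

The next theorem shows that $8$ is the correct threshold.

\begin{theorem}\label{sharp}
Suppose that $0\le\kappa<8$. Then there is a deterministic continuous $\varphi:[0,T]\to\RR$ such that, almost surely, $\varphi+\sqrt\kappa B$ does not generate a curve.
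\end{theorem}

We do not decide the single remaining value $\kappa=8$.

Now let $B^\beta$ denote fractional Brownian motion of Hurst index $\beta$, the continuous centred Gaussian process with $B^\beta_0=0$ and $\EE|B^\beta_t-B^\beta_s|^2=|t-s|^{2\beta}$. We call a curve $\gamma$ \emph{space-filling} if $\gamma[s,t]$ has non-empty interior whenever $s<t$.

\begin{theorem}\label{fbm}
Suppose that $0<\beta<1/2$, $c\ne0$ and $\varphi:[0,T]\to\RR$ is continuous. Then almost surely $\varphi+cB^\beta$ is $\alpha$-regular for every $\alpha<1$ and generates a space-filling curve $\gamma$, and $\partial H_t$ has Hausdorff dimension $1$ for every $t$. If $\varphi=0$, then $\gamma$ is H\"older continuous of every order less than $\beta$.
\end{theorem}

For $\beta>1/2$ one gets a slit by applying \cite{MR} on short intervals, and $\beta=1/2$ is SLE. Hence every multiple of every fractional Brownian motion almost surely generates a curve.

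Following \cite{HSY}, a subset of a Banach space is called \emph{prevalent} if it contains a Borel set all of whose translates have full measure for one compactly supported probability measure. In finite dimensions this means that its complement has Lebesgue measure zero.

\begin{corollary}\label{prevalent}
The driving functions which generate a space-filling curve, and which are $\alpha$-regular for every $\alpha<1$, are prevalent in $C[0,T]$. They are also prevalent in the H\"older space $C^\lambda[0,T]$ for each $0<\lambda<1/2$.
\end{corollary}

Without noise, uniform convergence of driving functions does not imply uniform convergence of their curves, even when all the curves exist (see \cite{SS}). The noise restores this property too.

\begin{corollary}\label{stable}
Suppose that $\kappa>8$ and $0<\alpha<\alpha_\kappa$, and let $\gamma^\varphi$ be the curve generated by $\varphi+\sqrt\kappa B$. If $\|\varphi\|,\|\psi\|\le R$ and $\|\varphi-\psi\|\le1$, then
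\[
\EE\left[\|\gamma^\varphi-\gamma^\psi\|\,\mathbf 1_{\{\|\sqrt\kappa B\|\le R\}}\right]\le C(\kappa,\alpha,T,R)\,\|\varphi-\psi\|^{\alpha/(1+\alpha)}.
\]
In particular, $\varphi\mapsto\gamma^\varphi$ is continuous in probability for the supremum norms.
\end{corollary}

Section 2 contains the deterministic facts that we need. We prove the energy inequality and Theorem \ref{main} in Section 3, and Theorem \ref{sharp} in Section 4. In Section 5 we deduce Theorem \ref{fbm} and the two corollaries. Section 6 deals with multiple slits and the radial equation.

\section{Regular driving functions and their curves}
We begin with some standard consequences of (\ref{loewner}); see \cite{Law}.

\subsection*{The flow of a point}\ \\
For $t<\tau(\zeta)$ we write
\[
Z_t=X_t+iY_t=g_t(\zeta)-\xi(t),\qquad \Upsilon_t=\frac{Y_t}{|g_t'(\zeta)|},
\]
and display the argument $\zeta$ when necessary. Then $\Upsilon_0=\im\zeta$ and
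\begin{equation}\label{flow}
\frac{d}{dt}\log Y_t=-\frac{2}{|Z_t|^2},\qquad
\frac{d}{dt}\log\Upsilon_t=-\frac{4Y_t^2}{|Z_t|^4}.
\end{equation}
Note that $\Upsilon_t(f_t(z))=y|f_t'(z)|$. Since $2\Upsilon_t$ is the conformal radius of $H_t$ at $\zeta$,
\begin{equation}\label{koebe}
\tfrac12\Upsilon_t\le\dist(\zeta,\partial H_t)\le2\Upsilon_t .
\end{equation}
Integrating along the trajectory which reaches $z$ at time $t$ gives
\begin{equation}\label{crude}
|f_t(z)-z|\le\frac{2t}{y},\quad
\big|\log|f_t'(z)|\big|\le\frac{2t}{y^2},\quad
y|f_t'(z)|\le\im f_t(z)\le\sqrt{y^2+4t}.
\end{equation}
We also have $\dot f_t(z)=-2f_t'(z)/(z-\xi(t))$. The set $\HH\setminus H_t$ is bounded, and both $f_t$ and $g_t$ map bounded sets to bounded sets.

If $\tau(\zeta)\le T$, then $Z_t\to0$ as $t\uparrow\tau(\zeta)$. Indeed, $\liminf|Z_t|=0$. Moreover $|Z_t|$ cannot cross an interval $[\epsilon/2,\epsilon]$ infinitely often, because $|\dot g_t|\le4/\epsilon$ during a crossing and $\xi$ is uniformly continuous.

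Finally, suppose that $\tilde f_t$ comes from a function $\tilde\xi$ with $\|\xi-\tilde\xi\|\le\epsilon$. Then, as in \cite{JVRW},
\begin{equation}\label{compare}
|f_t(z)-\tilde f_t(z)|\le\epsilon\,y^{-1}\sqrt{y^2+4t}.
\end{equation}
To see this, run both equations backwards from the point $z$ at time $t$. The difference $D$ of the solutions satisfies $|\dot D|\le(|D|+\epsilon)(|Z|^{-2}+|\tilde Z|^{-2})$. Gronwall's inequality, (\ref{flow}) and (\ref{crude}) now give (\ref{compare}). It follows that $\Lambda_{\alpha,R}$ is lower semicontinuous on $C[0,T]$, so the $\alpha$-regular functions form a Borel set.

\medskip
The following lemma needs no modulus of continuity for $\xi$.

\begin{lemma}\label{curve}
Suppose that $\xi$ is $\alpha$-regular. Then $f_t(z)$ extends continuously to $[0,T]\times\overline\HH$, and each $f_t$ is locally $\alpha$-H\"older on $\overline\HH$. The curve $\gamma(t)=f_t(\xi(t))$ satisfies $H_t=\HH\setminus\gamma[0,t]$. If $R\ge\|\xi\|$ and $y=|t-s|^{1/2}+|\xi(t)-\xi(s)|\le1$, then
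\begin{equation}\label{modulus}
|\gamma(t)-\gamma(s)|\le(3+2/\alpha)\,\Lambda_{\alpha,R}(\xi)\,y^\alpha.
\end{equation}
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_{\alpha,R}(\xi)$. For $|x|,|x'|\le R$ and $0<y'<y\le1$, integration gives
\begin{align*}
|f_t(x+iy)-f_t(x+iy')|&\le\Lambda y^\alpha/\alpha,\\
|f_t(x+iy)-f_t(x'+iy)|&\le\Lambda y^{\alpha-1}|x-x'|,\\
|f_t(x+iy)-f_s(x+iy)|&\le2\Lambda y^{\alpha-2}|t-s|.
\end{align*}
These imply the continuous extension, the H\"older continuity and (\ref{modulus}).

If $\tau=\tau(\zeta)\le t$, then $\zeta=f_s(g_s(\zeta))\to f_\tau(\xi(\tau))$ as $s\uparrow\tau$, so $\zeta\in\gamma[0,t]$. Conversely, $\gamma(s)\in\partial H_s$, so $\gamma(s)\notin H_t$ when $s\le t$.
\end{proof}

\begin{lemma}\label{interior}
Suppose that $\xi$ is $\alpha$-regular for some $\alpha>1/2$. Then $\HH\setminus H_T$ has non-empty interior.
\end{lemma}
\begin{proof}
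Let $f=f_T$. Since $H_T\ne\HH$ and $\partial H_T=f(\RR)$, the bounded open set $\{x\in\RR:\im f(x)>0\}$ is non-empty. Let $(x_1,x_2)$ be one of its components. If $f(x_1)\ne f(x_2)$, then $f[x_1,x_2]$ contains a crosscut of $\HH$. The bounded domain which it cuts off does not meet $H_T$, and we are done.

Suppose instead that $f(x_1)=f(x_2)=v\in\RR$. The set $\{x:f(x)=v\}$ has measure zero. So we can choose $0<d<(x_2-x_1)/2$ such that the images of the two semicircles $|z-x_j|=d$ stay at a distance $c>0$ from $v$. For small $r$, the semicircles $|z-x_j|=r$ are mapped into $\{|\zeta-v|\le Cr^\alpha\}$.

Put $\ell=\log(c/(Cr^\alpha))$. Consider the metric $|d\zeta|/|\zeta-v|$ on the half-annulus $\{\zeta\in\HH:Cr^\alpha<|\zeta-v|<c\}$, extended by zero. Its total area is $\pi\ell$. The image of each radial segment of $A_j=\{z\in\HH:r<|z-x_j|<d\}$ has length at least $\ell$. By the Cauchy--Schwarz inequality, $f(A_j)$ has area at least $\pi\ell^2/\log(d/r)$. Since $f(A_1)$ and $f(A_2)$ are disjoint, $2\ell\le\log(d/r)$. Letting $r\to0$ gives $2\alpha\le1$, a contradiction.
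\end{proof}

\section{An energy inequality for the Loewner maps}
In this section $\xi=\varphi+W$, where $W=\sqrt\kappa B$ and $\kappa>0$. Constants denoted by $c$ and $C$ are deterministic and do not depend on $\varphi$. We take $1<q\le2$ and $0<b<1$, and define $a$ and $p$ by
\begin{equation}\label{exponents}
a=2+\kappa\,\frac{q-1}{q}\,b(1-b),\qquad
pq=2+\kappa\,\frac{q-1}{2q}\,b(2-b).
\end{equation}
Note that $pq-a=\kappa(q-1)b^2/(2q)>0$. We will use the following form of Hardy's inequality.

\begin{lemma}\label{hardy}
Suppose that $u\ge0$ is a $C^2$ function on $\RR$, and that $u,u',u''$ decay faster than any power. Let $x_0\in\RR$, $y>0$ and $r=|x+iy-x_0|$. Then
\[
\frac{\kappa q}{2}\int_\RR u^{q-1}u''\,dx\le
\int_\RR u^q\left(\frac{4-2a}{r^2}+\frac{(4pq-8)y^2}{r^4}\right)dx .
\]
\end{lemma}
\begin{proof}
Let $m$ be a smooth real function with $m$ and $m'$ bounded. Since $(u')^2\ge2muu'-m^2u^2$, for $\epsilon>0$ we have
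\begin{align*}
\int(u+\epsilon)^{q-1}u''&=-(q-1)\int(u+\epsilon)^{q-2}(u')^2\\
&\le-(q-1)\int(u+\epsilon)^{q-2}(2muu'-m^2u^2).
\end{align*}
We let $\epsilon\to0$, using $(u+\epsilon)^{q-2}u\le u^{q-1}$, and integrate by parts again. This gives
\begin{equation}\label{riccati}
\int u^{q-1}u''\le(q-1)\int\left(\frac{2m'}{q}+m^2\right)u^q .
\end{equation}
For $m=2b(x-x_0)/(qr^2)$ we find that
\[
\frac{2m'}{q}+m^2=\frac{4}{q^2}\left(-\frac{b(1-b)}{r^2}+\frac{b(2-b)y^2}{r^4}\right).
\]
The lemma now follows from (\ref{exponents}).
\end{proof}

Let $L=2+2\sqrt T$, and define a weight on $\HH$ by
\[
w(\zeta)=(1+|\zeta|)^{-1}\mathbf 1_{\{\im\zeta<L\}}.
\]
We put
\[
Q_t(z)=w(f_t(z))\,\big(y|f_t'(z)|\big)^p,\qquad U_t(z)=\EE\,Q_t(z+W_t).
\]
It is important that we translate by $W_t$ only, and not by $\xi(t)$. In this way $\varphi$ is never differentiated. It only gives the position of the singularity, and Lemma \ref{hardy} holds for every position.

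\begin{proposition}\label{energy}
For every $\eta>0$ and $t\in[0,T]$,
\begin{equation}\label{energyineq}
\int_{\{y>\eta\}}U_t^q\,y^{-a}\,dx\,dy
+\eta^{-a}\int_0^t\!\!\int_\RR U_s(x+i\eta)^q\,\frac{2\eta\,dx\,ds}{|x+i\eta-\varphi(s)|^2}\le C_0,
\end{equation}
where $C_0=\int_\HH w^q\,y^{pq-a}\,dx\,dy<\infty$.
\end{proposition}
\begin{proof}
The constant $C_0$ is finite because $q>1$ and $pq>a$. By monotone convergence, it suffices to prove (\ref{energyineq}) with $w$ replaced, on both sides, by a non-negative smooth function of compact support in $\HH$.

Then $Q_t(z)$ is smooth in $z$ and continuously differentiable in $t$. By (\ref{crude}) and Cauchy's estimates, on $\{y\ge\eta\}$ it vanishes outside a deterministic compact set, and each of its spatial derivatives has a deterministic bound. Hence $U_t$ is smooth on $\{y\ge\eta\}$ and vanishes for large $y$. It has Gaussian decay in $x$, together with its spatial derivatives, uniformly in $t$.

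Since $Q_t(g_t(\zeta))=w(\zeta)\Upsilon_t(\zeta)^p$, equation (\ref{flow}) gives
\[
\dot Q_t+\frac{2}{z-\xi(t)}\cdot\nabla Q_t=-\frac{4py^2}{|z-\xi(t)|^4}\,Q_t ,
\]
where a complex function is regarded as a planar vector field. The function $Q_t$ is adapted and has no martingale part, so It\^o's formula gives
\[
d\big[Q_t(z+W_t)\big]=\left(\dot Q_t+\frac\kappa2\,\partial_x^2Q_t\right)(z+W_t)\,dt+\partial_xQ_t(z+W_t)\,dW_t .
\]
The last integrand is bounded. Also $(z+W_t)-\xi(t)=z-\varphi(t)$ is deterministic. Taking expectations, we obtain the closed equation
\begin{equation}\label{pde}
\dot U_t=\frac\kappa2\,\partial_x^2U_t-V\cdot\nabla U_t-\frac{4py^2}{r^4}\,U_t,
\qquad V=\frac{2}{z-\varphi(t)},\quad r=|z-\varphi(t)|.
\end{equation}

The vertical component of $V$ is $-2y/r^2$, and $\operatorname{div}V=2\re V'=-4/r^2+8y^2/r^4$. Therefore
\[
\operatorname{div}(y^{-a}V)=y^{-a}\left(\frac{2a-4}{r^2}+\frac{8y^2}{r^4}\right).
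\]
We multiply (\ref{pde}) by $qU_t^{q-1}y^{-a}$ and integrate over $\{y>\eta\}$. The divergence theorem gives
\begin{multline*}
\frac{d}{dt}\int_{\{y>\eta\}}U_t^q\,y^{-a}\,dx\,dy
+\eta^{-a}\int_\RR U_t(x+i\eta)^q\,\frac{2\eta\,dx}{|x+i\eta-\varphi(t)|^2}\\
=\int_\eta^\infty y^{-a}\int_\RR\left[\frac{\kappa q}{2}U_t^{q-1}\partial_x^2U_t
+U_t^q\left(\frac{2a-4}{r^2}+\frac{(8-4pq)y^2}{r^4}\right)\right]dx\,dy .
\end{multline*}
By Lemma \ref{hardy} with $x_0=\varphi(t)$, the inner integral is at most $0$. We integrate in $t$ and use $U_0=wy^p$.
\end{proof}

The boundary term in (\ref{energyineq}) will control the random variable
\[
N(\eta)=\eta^{-2}\int_0^T\!\!\int_\RR Q_s(x+i\eta)\,\frac{2\eta\,dx\,ds}{|x+i\eta-\xi(s)|^2}.
\]
This is a weighted area of the set of points which flow across the line $y=\eta$. The next lemma shows that it detects a large derivative, however short the time for which the derivative is large.

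\begin{lemma}\label{flux}
Suppose that $p\ge2$, $t\in[0,T]$, $0<y\le1$ and $2y\le\eta\le4y$. Then
\[
\big(y|f_t'(z)|\big)^p\le Cy^p+C\big(1+|f_t(z)|\big)N(\eta).
\]
\end{lemma}
\begin{proof}
The $C^1$ map $F(s,u)=f_s(u+i\eta)$ has Jacobian of absolute value
\[
J(s,u)=|f_s'(u+i\eta)|^2\,\frac{2\eta}{|u+i\eta-\xi(s)|^2}.
\]
Thus
\begin{equation}\label{area}
N(\eta)=\int_0^T\!\!\int_\RR w(F)\,\Upsilon_s(F)^{p-2}\,J\,du\,ds .
\end{equation}

Let $\delta=y|f_t'(z)|$, so that $\delta\le L$ by (\ref{crude}). Let $A$ be the image under $f_t$ of the disc with centre $z$ and radius $y/2$. By Koebe's distortion theorem, $A$ has area at least $c\delta^2$ and diameter at most $C\delta$, and $\Upsilon_t\ge c\delta$ on $A$. By (\ref{crude}), $A$ lies below the line $\im\zeta=L$. Hence $w\ge C^{-1}(1+|f_t(z)|)^{-1}$ on $A$.

If $c\delta\le4y$ there is nothing to prove. Otherwise, every $\zeta\in A$ satisfies
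\[
Y_0(\zeta)=\Upsilon_0(\zeta)\ge c\delta>\eta>Y_t(\zeta).
\]
So $\zeta=F(s,u)$ for some $s\in(0,t)$ and $u\in\RR$, and $\Upsilon_s(\zeta)\ge\Upsilon_t(\zeta)\ge c\delta$. Changing variables in (\ref{area}) gives $N(\eta)\ge C^{-1}\delta^p(1+|f_t(z)|)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma=\sqrt{\kappa+8}>4$ and $\rho=4(\sigma-4)$. Then
\[
\kappa-8-\rho=\sigma(\sigma-4)>0,\qquad 8+\rho=4(\sigma-2),\qquad 2\kappa-\rho=2\sigma(\sigma-2).
\]
We choose
\[
q=\frac{8+2\rho}{8+\rho}\in(1,2),\qquad b=\frac{4+\rho}{\kappa}\in(0,1).
\]
Since $\kappa b(q-1)/q=\rho/2$, equation (\ref{exponents}) gives
\[
p=\frac{(8+\rho)(2\kappa-\rho)}{8\kappa}=2+\frac{\rho(2\kappa-8-\rho)}{8\kappa}>2,
\qquad
\frac aq-2=\frac{\rho(\kappa-8-\rho)}{4\kappa}=p\,\alpha_\kappa .
\]

Replacing $x$ by $x+W_s$ in the definition of $N(\eta)$ and taking expectations, we get
\[
\EE N(\eta)=\eta^{-2}\int_0^T\!\!\int_\RR U_s(x+i\eta)\,\frac{2\eta\,dx\,ds}{|x+i\eta-\varphi(s)|^2}.
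\]
The measure in this integral has total mass $2\pi T$. So by H\"older's inequality and Proposition \ref{energy},
\[
\EE N(\eta)\le\eta^{-2}(2\pi T)^{1-1/q}(C_0\eta^a)^{1/q}=C\eta^{p\alpha_\kappa}.
\]
As $\alpha<\alpha_\kappa$, the random variable
\[
M=1+\sum_{n=0}^\infty2^{np\alpha}N(2^{1-n})
\]
satisfies $\EE M\le C$. For $2^{-n-1}<y\le2^{-n}$, we apply Lemma \ref{flux} with $\eta=2^{1-n}$. Since $p>2$, this gives
\begin{equation}\label{almost}
|f_t'(z)|\le C\sqrt{M(1+|f_t(z)|)}\;y^{\alpha-1}\qquad(0\le t\le T,\ 0<y\le1).
\end{equation}
Hence $\big|\partial_y\sqrt{1+|f_t(z)|}\big|\le C\sqrt M\,y^{\alpha-1}$. For $|x|\le R$ we have $|f_t(x+i)|\le R+1+2T$ by (\ref{crude}). Integrating downwards from $y=1$, we find that $1+|f_t(z)|\le CM$ for $|x|\le R$ and $0<y\le1$. Then (\ref{almost}) gives $\Lambda_{\alpha,R}(\xi)\le CM$, which proves (\ref{mainbound}). The statements about $\gamma$ follow from Lemma \ref{curve}.

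By \cite[Theorem 1.1]{JVL}, the SLE$_\kappa$ curve is almost surely not H\"older continuous of any order greater than
\[
1-\frac{\kappa}{24+2\kappa-8\sqrt{\kappa+8}}=\frac{\alpha_\kappa}{2}.
\]
If $\sqrt\kappa B$ is $\alpha$-regular, then (\ref{modulus}) makes this curve H\"older continuous of every order less than $\alpha/2$. This proves the last statement.
\end{proof}

\subsection*{An extension:}\ \\
The first term of (\ref{energyineq}) gives a result at a fixed time, whose threshold is the other phase transition of SLE.

\begin{proposition}\label{fixed}
Suppose that $\kappa>4$, that $\varphi$ is continuous and that $t\in[0,T]$ is fixed. Then $f_t$ is almost surely locally H\"older continuous on $\overline\HH$, with an exponent depending only on $\kappa$.
\end{proposition}
\begin{proof}
Take $b=1/2$ and $1<q<\min(2,\kappa/4)$. Then
\[
a-1-q=(q-1)\left(\frac{\kappa}{4q}-1\right)>0 .
\]
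Choose $0<\theta<p$ with $q\theta<a-1-q$, and let $S=[-R,R]\times(0,2]$. Letting $\eta\to0$ in (\ref{energyineq}) and using H\"older's inequality, we get
\[
\int_SU_t\,y^{-2-\theta}\,dx\,dy\le C_0^{1/q}\left(\int_Sy^{(a-2q-q\theta)/(q-1)}\,dx\,dy\right)^{1-1/q}<\infty .
\]
As $R$ is arbitrary, $Q_t\,y^{-2-\theta}$ is almost surely integrable on bounded subsets of $\{0<y\le2\}$. On bounded subsets of $\{0<y\le3/2\}$, the function $w\circ f_t$ is bounded below. By Koebe's distortion theorem on the disc with centre $z$ and radius $y/2$, it follows that $(y|f_t'(z)|)^py^{-\theta}$ is bounded on bounded subsets of $\{0<y\le1\}$. This gives the exponent $\theta/p$.
\end{proof}

The value $\kappa=4$ cannot be included, because the complement of SLE$_4$ is not a H\"older domain \cite{KMS}.

\section{Driving functions that are not regularized}
The aim of this section is to prove Theorem \ref{sharp}. For $4<\kappa<8$, the SLE curve closes off bubbles. We will add very thin spikes to its driving function. They leave a bubble intact, but force the tip to sweep round it infinitely often just before it closes.

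We say that $\xi$ \emph{swallows} $\zeta\in\HH$ if $\tau(\zeta)\le T$ and $\inf_{t<\tau(\zeta)}\Upsilon_t(\zeta)>0$. We call $\xi$ \emph{oscillating} if it swallows a point $\zeta$ for which $X_t/Y_t$ is unbounded both above and below on $[0,\tau(\zeta))$.

\begin{lemma}\label{oneside}
An oscillating driving function does not generate a curve.
\end{lemma}
\begin{proof}
Suppose that $\xi$ generates $\gamma$ and swallows $\zeta$ at time $\tau$. We will show that $X_t/Y_t$ is bounded on one side. By (\ref{koebe}), $\zeta\notin\gamma[0,\tau]$. Let $D$ be the component of $\HH\setminus\gamma[0,\tau]$ containing $\zeta$, so that $D\subset H_t$ for $t<\tau$. Choose $v\in\partial D\setminus\{\gamma(\tau)\}$. Then choose $s<\tau$ and a neighbourhood $O$ of $v$ which does not meet $\gamma[s,\tau]$. Note that $v\in\RR\cup\gamma[0,s]$, so $v\in\partial H_s$.

Since $\RR\cup\gamma[0,s]$ is locally connected, $f_s$ extends continuously to $\overline\HH$ (see \cite[Chapter 2]{Pom}). So there is a real $x_0$ in the closure of $g_s(D)$ with $f_s(x_0)=v$. For small $r$, the half-disc $\Delta=\{z\in\HH:|z-x_0|<2r\}$ is mapped by $f_s$ into $O\cap H_s$. Its image is connected, misses $\gamma[0,\tau]$ and meets $D$. Hence $\Delta\subset g_s(D)$.

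For $s\le t<\tau$, the map $G_t=g_t\circ f_s$ satisfies $0<\im G_t(z)\le\im z$ on $g_s(D)$. By Schwarz reflection it extends to a univalent map on the domain $\Omega$ formed by $g_s(D)$, its mirror image and the interval $(x_0-2r,x_0+2r)$. Since $\Upsilon_t(\zeta)$ is bounded below, $|G_t'(g_s(\zeta))|$ is at most a constant times $Y_t$. So by the distortion theorem, for each compact $A\subset\Omega$,
\begin{equation}\label{close}
|G_t(z)-g_t(\zeta)|\le C_AY_t\qquad(z\in A,\ s\le t<\tau).
\end{equation}
In particular the maps $G_t$ are locally bounded. By Vitali's theorem, $G_t(z)$ is continuous on $[s,\tau)\times\Omega$.

We claim that $G_u(x_0)\ne\xi(u)$ for $s<u<\tau$. Apply the first equation of (\ref{flow}) to the point $f_s(x+iy)$ and let $y\to0$. Fatou's lemma gives
\[
\int_s^t\frac{2\,du}{|G_u(x)-\xi(u)|^2}\le-\log G_t'(x)\qquad(|x-x_0|\le r,\ s<t<\tau).
\]
Thus the left-hand side is integrable over $I=(x_0-r,x_0+r)$. If $G_u(x_0)=\xi(u)$ for some $u\in(s,t)$, then $\xi(u)\in G_u(I)$ for an open set of $u$. For each such $u$ we have $\int_I|G_u(x)-\xi(u)|^{-2}dx=\infty$. This contradiction proves the claim.

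Hence $G_t(x_0)-\xi(t)$ has constant sign on $(s,\tau)$. By (\ref{close}) it differs from $X_t$ by at most a constant times $Y_t$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose first that $4<\kappa<8$. We begin by finding a continuous $\varphi$ on $[0,1]$, vanishing at both ends, such that $\varphi+\sqrt\kappa B$ is oscillating with probability at least $1/2$.

By \cite[Theorem 6.4]{RS}, a fixed point of $\HH$ almost surely has finite lifetime for SLE$_\kappa$ and does not lie on the curve. By scaling, we can therefore choose $\zeta\in\HH$ and $d>0$ as follows. Let $\tau$ be the lifetime of $\zeta$ for $\sqrt\kappa B$, and let $D_n$ be the open disc with centre $\zeta$ and radius $(1+2^{-n})d$. Then the event
\[
E_0=\{\tau<1\text{ and }D_0\subset H_t\text{ for all }t<\tau\}
\]
has probability greater than $1/2$. On $E_0$, Harnack's inequality for $\im g_t$ shows that every point of $D_0$ has lifetime $\tau$. We fix a countable dense set $S\subset(0,1)$ with $\PP(\tau\in S)=0$, and remove $\{\tau\in S\}$ from $E_0$.

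Let $\mathcal O_n\subset C[0,1]$ be the set of driving functions for which $X_t(\zeta)/Y_t(\zeta)$ takes both a value greater than $n$ and a value less than $-n$. It is open, by the continuous dependence of solutions of (\ref{loewner}) on $\xi$.

Starting from $\varphi_0=0$ and $h_0=1$, we construct deterministic continuous functions $\varphi_n$ vanishing at $0$ and $1$, numbers $0<h_n\le h_{n-1}/2$, and events $E_n\subset E_{n-1}$. They will satisfy $\|\varphi_n-\varphi_{n-1}\|\le h_{n-1}$ and $\PP(E_n)>1/2$. On $E_n$, the function $\xi_n=\varphi_n+\sqrt\kappa B$ will have two properties:
\begin{itemize}
\item[(a)] every point of $D_n$ has lifetime $\tau$ for $\xi_n$;
\item[(b)] every continuous $\xi$ with $\|\xi-\xi_n\|\le2h_n$ belongs to $\mathcal O_n$.
\end{itemize}

Suppose that (a) holds at stage $n-1$. Write $h=h_{n-1}$, and let $g_t$ and $Z_t=Z_t(\zeta)$ refer to $\xi_{n-1}$. On $E_{n-1}$ we have $Z_t\to0$ as $t\uparrow\tau$. So there is a deterministic finite set $F\subset S$ for which the event
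\[
E'=E_{n-1}\cap\{|Z_s|<h/(n+2)\text{ for some }s\in F\text{ with }s<\tau\}
\]
has probability greater than $1/2$. Let $\psi_k$ be a continuous function with $\|\psi_k\|=h$ which vanishes outside the $1/k$-neighbourhood of $F$, and which takes both values $\pm h$ within $1/k$ of each point of $F$. Let $g_t^k$ be the flow driven by $\xi_{n-1}+\psi_k$.

Fix a sample in $E'$, a time $s$ as in its definition, and $t_1<\tau$ with $[t_1,\tau]\cap F=\emptyset$. The function $\im g_t$ is bounded below on $[0,t_1]\times\overline{D_n}$, and $\psi_k\to0$ in $L^1$. So Gronwall's inequality shows that $g^k_t\to g_t$ uniformly on this set. For large $k$, it follows that $g^k_{t_1}(D_n)\subset g_{t_1}(D_{n-1})$, while $\psi_k=0$ on $[t_1,\tau]$. Hence every point of $D_n$ has lifetime $\tau$ for $\xi_{n-1}+\psi_k$.

Moreover, along times $t\to s$ at which $\psi_k(t)=\mp h$, we have
\[
g^k_t(\zeta)-\xi_{n-1}(t)-\psi_k(t)\to Z_s\pm h,\qquad
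\frac{\pm\re(Z_s\pm h)}{\im Z_s}>n+1 .
\]
Thus $\xi_{n-1}+\psi_k\in\mathcal O_n$ for large $k$. We can now fix a deterministic $k$, so large that $\psi_k(0)=\psi_k(1)=0$ and both conclusions hold on a subset of $E'$ of probability greater than $1/2$. Put $\varphi_n=\varphi_{n-1}+\psi_k$. Since $\mathcal O_n$ is open, for small enough $h_n$ property (b) also holds on a subset $E_n$ of probability greater than $1/2$. This completes the induction.

Let $\varphi=\lim\varphi_n$ and $\xi=\varphi+\sqrt\kappa B$, so that $\|\xi-\xi_n\|\le2h_n$. On $\bigcap E_n$, which has probability at least $1/2$, the function $\xi$ lies in every $\mathcal O_n$. Suppose that the trajectory of $\zeta$ for $\xi$ exists at time $t$. Then so does its trajectory for $\xi_n$ when $n$ is large, and hence $t<\tau$. By (a) and (\ref{koebe}), $\Upsilon_t(\zeta)\ge d/2$ for each $\xi_n$, and therefore also for $\xi$. So $\xi$ swallows $\zeta$ and is oscillating.

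Being oscillating is invariant under Brownian scaling and under adding a constant. Also, if the restriction of $\xi$ to a subinterval $[t_0,t_1]$ is oscillating, then so is $\xi$. Indeed, replacing the swallowed point $\zeta$ by $f_{t_0}(\zeta)$ leaves $Z_t$ unchanged and multiplies $\Upsilon_t$ by $|f_{t_0}'(\zeta)|$. Now define a continuous $\varphi^*$ on $[0,T]$ by $\varphi^*(0)=0$ and
\[
\varphi^*\big(2^{-j}T(1+u)\big)=(2^{-j}T)^{1/2}\varphi(u)\qquad(0\le u\le1,\ j\ge1).
\]
The intervals $[2^{-j}T,2^{1-j}T]$ give independent trials, each successful with probability at least $1/2$. So $\varphi^*+\sqrt\kappa B$ is almost surely oscillating.

Finally, suppose that $0\le\kappa\le4$. Take the function $\varphi^*$ constructed for the value $6$, and an independent Brownian motion $B'$. Then $\varphi^*+\sqrt{6-\kappa}B'+\sqrt\kappa B$ is almost surely oscillating. By Fubini's theorem, this remains true when $B'$ is replaced by a suitable fixed sample. In all cases Lemma \ref{oneside} finishes the proof.
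\end{proof}

\section{Applying Theorem \ref{main}}
For $\beta<1/2$, fractional Brownian motion dominates every multiple of Brownian motion at high frequencies. So after a harmless correction at low frequencies, we can split off a Brownian part with $\kappa$ as large as we please.

\begin{proof}[Proof of Theorem \ref{fbm}]
For a step function $k$ on $[0,T]$, let $\hat k(\omega)=\int k(t)e^{i\omega t}dt$. Say that a centred Gaussian process $G$ with $G_0=0$ has \emph{density} $\mu$ if
\[
\operatorname{Var}\int k\,dG=\int_\RR|\hat k(\omega)|^2\mu(\omega)\,d\omega
\]
for all such $k$. The process $\sqrt\kappa B$ has density $\kappa/2\pi$. By the spectral representation of fractional Brownian motion, $cB^\beta$ has density $\mu_\beta(\omega)=c'|\omega|^{1-2\beta}$ for some $c'>0$.

Given $\alpha<1$, choose $\kappa>8$ with $\alpha_\kappa>\alpha$. Then choose $K$ so that $\mu_\beta(\omega)\ge\kappa/2\pi$ for $|\omega|>K$. Let $S$ and $G$ be processes, independent of $B^\beta$ and $B$, with densities
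\[
\frac{\kappa}{2\pi}\mathbf 1_{\{|\omega|\le K\}}\qquad\text{and}\qquad
\mu_\beta-\frac{\kappa}{2\pi}\mathbf 1_{\{|\omega|>K\}}
\]
respectively. The process $S$ is the integral of a stationary Gaussian process of finite variance, so $\dot S\in L^2[0,T]$ almost surely. The density of $G$ is at most $\mu_\beta$, so $G$ has a continuous version. Comparing densities, we see that
\[
cB^\beta+S\quad\text{and}\quad G+\sqrt\kappa B
\]
have the same law. By Theorem \ref{main}, applied conditionally on $G$, the function $\varphi+cB^\beta+S$ is almost surely $\alpha$-regular. By Fubini's theorem, this remains true with $S$ replaced by some deterministic $S^*$ with $S^*(0)=0$ and $\dot S^*\in L^2[0,T]$.

Since $|\hat k|^2\le T\|k\|_{L^2}^2$, Plancherel's theorem gives
\[
\int_{|\omega|>1/T}|\hat k|^2\,d\omega\ge(2\pi-2)\|k\|_{L^2}^2 .
\]
Hence $|\int k\,dS^*|^2\le C\operatorname{Var}\int k\,d(cB^\beta)$ for all step functions $k$. This says that $S^*$ belongs to the Cameron--Martin space of $cB^\beta$, so the laws of $cB^\beta+S^*$ and $cB^\beta$ are equivalent. Thus $\xi=\varphi+cB^\beta$ is almost surely $\alpha$-regular, and we can let $\alpha\uparrow1$ along a sequence.

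By Lemma \ref{curve}, $\xi$ generates a curve $\gamma$. The connected set $\partial H_t=f_t(\RR)$ has dimension $1$, because $f_t$ is locally H\"older of every order less than $1$. When $\varphi=0$, the H\"older continuity of $\gamma$ follows from (\ref{modulus}).

For rational $s<t$, the function $\xi(s+\cdot)$ on $[0,t-s]$ is, up to an additive constant, of the form just considered. Its final domain is $g_s(H_t)$. By Lemma \ref{interior}, $\HH\setminus g_s(H_t)$ almost surely has non-empty interior. Its image under $f_s$ is $H_s\setminus H_t$, which is contained in $\gamma[s,t]$. So $\gamma$ is space-filling.
\end{proof}

The use of fractional Brownian motion to prove the prevalence of a regularizing property follows Galeati and Gubinelli \cite{GG}, who treated ordinary differential equations using the theory of \cite{CG}.

\begin{proof}[Proof of Corollary \ref{prevalent}]
Consider the Borel set of functions which are $\alpha$-regular for all $\alpha<1$, on $[0,T]$ and on every subinterval with rational endpoints. By the last proof, its members generate space-filling curves, and each of its translates has full measure for the law of $B^\beta$ when $\beta<1/2$. Choose $\lambda<\lambda'<\beta<1/2$, and condition this law on a closed ball of $C^{\lambda'}[0,T]$ of positive measure. The resulting measure has compact support in both $C^\lambda[0,T]$ and $C[0,T]$.
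\end{proof}

\begin{proof}[Proof of Corollary \ref{stable}]
Let $\epsilon=\|\varphi-\psi\|>0$ and $y=\epsilon^{1/(1+\alpha)}$, so that $\epsilon\le y\le1$. Let $\Lambda$ be the sum of the values of $\Lambda_{\alpha,2R}$ at the two driving functions. If $\|\sqrt\kappa B\|\le R$, then the first two inequalities in the proof of Lemma \ref{curve}, together with (\ref{compare}), give
\[
\|\gamma^\varphi-\gamma^\psi\|\le\frac{\Lambda y^\alpha}{\alpha}+\Lambda y^{\alpha-1}\epsilon+\frac{\epsilon\sqrt{1+4T}}{y}\le C(1+\Lambda)\,y^\alpha .
\]
We take expectations and use (\ref{mainbound}).
\end{proof}

\section{Generalizing Theorem \ref{main}}
\subsection{Multiple slits}
Suppose that $\lambda_1,\dots,\lambda_n$ are positive continuous functions on $[0,T]$ with sum $1$. The Loewner equation with $n$ driving functions is
\[
\dot g_t(\zeta)=\sum_{k=1}^n\frac{2\lambda_k(t)}{g_t(\zeta)-\xi_k(t)},\qquad g_0(\zeta)=\zeta.
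\]
We define $H_t$, $f_t$ and $\Lambda_{\alpha,R}$ as before. In the next theorem the driving functions may collide or cross in any way.

\begin{theorem}\label{multi}
Suppose that $\kappa>8$, $0<\alpha<\alpha_\kappa$ and $\xi_k=\varphi_k+\sqrt\kappa B$, where the $\varphi_k$ are continuous. Then (\ref{mainbound}) holds, with a constant independent of $n$, the $\lambda_k$ and the $\varphi_k$. Almost surely the functions $\gamma_k(t)=f_t(\xi_k(t))$ are continuous curves, and $H_t=\HH\setminus\bigcup_k\gamma_k[0,t]$ for all $t$.
\end{theorem}
\begin{proof}
The bounds (\ref{crude}) are unchanged. The right-hand sides of (\ref{flow}) and (\ref{pde}) are replaced by their averages over $k$ with weights $\lambda_k(t)$. We apply Lemma \ref{hardy} with $x_0=\varphi_k(t)$ and average in the same way. This proves (\ref{energyineq}) with the kernel
\[
\sum_{k=1}^n\frac{2\eta\,\lambda_k(s)}{|x+i\eta-\varphi_k(s)|^2},
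\]
whose integral in $x$ is still $2\pi$. We use the same kernel, with $\xi_k$ in place of $\varphi_k$, in $N(\eta)$. It also replaces the old kernel in the Jacobian $J$, so (\ref{area}) holds. The proofs of Lemma \ref{flux} and of (\ref{mainbound}) now apply without change.

If $\tau=\tau(\zeta)\le T$, then $g_s(\zeta)$ has some $\xi_k(\tau)$ as a limit point when $s\uparrow\tau$. So the proof of Lemma \ref{curve} gives the remaining statements.
\end{proof}

\subsection{Radial Loewner evolution}
In the unit disc $\mathbb D$, the radial equation is
\[
\dot G_t(\zeta)=G_t(\zeta)\,\frac{e^{i\xi(t)}+G_t(\zeta)}{e^{i\xi(t)}-G_t(\zeta)},\qquad G_0(\zeta)=\zeta .
\]
We write $F_t=G_t^{-1}$.

\begin{theorem}\label{radial}
Suppose that $\kappa>8$, $0<\alpha<\alpha_\kappa$ and $\xi=\varphi+\sqrt\kappa B$, where $\varphi$ is continuous. Then
\[
\EE\sup_{t\le T,\ z\in\mathbb D}(1-|z|)^{1-\alpha}|F_t'(z)|\le C(\kappa,\alpha,T).
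\]
Almost surely $\gamma(t)=F_t(e^{i\xi(t)})$ is a continuous curve, and $F_t(\mathbb D)=\mathbb D\setminus\gamma[0,t]$ for all $t$.
\end{theorem}
\begin{proof}
Write $G_t(e^{i\zeta})=e^{ig_t(\zeta)}$. Then $\dot g_t=v(g_t-\xi(t))$ with $v(z)=\cot(z/2)$. The maps $f_t=g_t^{-1}$ are univalent on $\HH$ and commute with translation by $2\pi$. We repeat Section 3 with $x\in\RR/2\pi\mathbb Z$, with $L=2+2T$ and with $w=\mathbf 1_{\{y<L\}}$.

Since $|v|\le\coth(y/2)$, we have $\im f_t(z)<L$ for $y\le3/2$. For each $\eta>0$ there are deterministic bounds for $|f_t(z)-z|$ and $|\log|f_t'(z)||$ on $\{y\ge\eta\}$. The function $\Upsilon_t$ still decreases, by the Schwarz lemma. Equation (\ref{pde}) becomes
\[
\dot U_t=\frac\kappa2\,\partial_x^2U_t-V\cdot\nabla U_t+p\left(\frac{\im V}{y}-\re V'\right)U_t,\qquad V=v(z-\varphi(t)).
\]
Inequality (\ref{riccati}) holds for periodic functions, and we use it with $m=(b/q)\re V$.

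The function $v(z)-2/z$ is odd, analytic in $|x|<2\pi$ and real on the real axis. So on $\{|x|\le\pi,\ 0<y\le L\}$, each of $\im v/y$, $\re v'$ and $(\re v)^2$ differs by a bounded amount from the corresponding expression for $2/z$. The terms which cancelled exactly in the proof of Proposition \ref{energy} therefore now cancel up to $C\int_{\{y>\eta\}}U_t^qy^{-a}\,dx\,dy$. By Gronwall's inequality, (\ref{energyineq}) holds with the kernel $-\im V$ and with $e^{CT}C_0$ in place of $C_0$.

This kernel has integral $2\pi$ over a period. We use the kernel $-\im v(x+i\eta-\xi(s))$ in $N(\eta)$, and it also appears in the Jacobian $J$. The proof of Lemma \ref{flux} now gives $(y|f_t'(z)|)^p\le Cy^p+CN(\eta)$. As before, it follows that $|f_t'(z)|\le CMy^{\alpha-1}$ for $y\le1$, where $\EE M\le C$.

We have $|F_t'(e^{iz})|\le|f_t'(z)|$, and $F_t'$ is bounded on $\{|z|\le1/e\}$ by the Schwarz--Pick lemma. This proves the estimate. The statements about $\gamma$ follow as in Lemma \ref{curve}.
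\end{proof}

\end{document}
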